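\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\coker}{coker}

\title{Flag characters, microlocal monodromy and the semicanonical basis}
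\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the flag characters of Berenstein and Rupel from representations of a Dynkin quiver to all modules over its preprojective algebra. Numbers of flags are replaced by graded traces of monodromy on vanishing cycles. The characters of generic modules form a bar-invariant quantization of Lusztig's dual semicanonical basis. We deduce that the entries of the transition matrix between the canonical and semicanonical bases are, up to an explicit sign, traces of microlocal monodromy.

A conjecture of Geiss, Leclerc and Schr\"oer, the quiver analogue of a conjecture of Lusztig, predicts that these entries are instead the signed multiplicities of characteristic cycles. We prove the conjecture for all gradable components, including the rigid ones, and disprove it in types $D_n$ ($n\ge 6$), $E_7$ and $E_8$. The counterexample is a generic module of dimension $24$ constructed from a M\"obius band.
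\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two goals:

$\bullet$ Quantize the generating function of flags in a module over a preprojective algebra.

$\bullet$ Determine how the canonical and semicanonical bases are related.

\medskip

Berenstein and Rupel \cite{BR} attach to a quiver representation $V$ over a finite field and to a word $\ii$ a generating function $X_{V,\ii}$ for the numbers of flags in $V$. For a Dynkin quiver, these functions are the images of one element of the dual quantum group $U_+^*$ under the Feigin homomorphisms $\Psi_\ii$. Their proof needs a hereditary category. They ask for a comparison with the work of Geiss, Leclerc and Schr\"oer \cite{GLS3} on flags in modules $M$ over the preprojective algebra $\Pi$, which is not hereditary. There one uses Euler characteristics of flag varieties, and generic modules give the dual of Lusztig's semicanonical basis \cite{Lu4}.

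We construct an element $X_M\in U_+^*$ for every $\Pi$-module $M$ (Theorem \ref{th:character}). It recovers the characters of \cite{BR} for quiver representations, and it specializes to the generating function of Euler characteristics.

The canonical basis and the semicanonical basis are both indexed by the orbits $O$ in the representation spaces of the quiver. Let $p_{O,O'}$ be the coefficient of the semicanonical element indexed by $O$ in the canonical element indexed by $O'$. Let $m_{O,O'}$ be the multiplicity of the conormal variety of $O$ in the characteristic cycle of the intersection complex of $\overline{O'}$. The conjecture of \cite[\S1.5]{GLS1}, in the form studied by Deng and Xu \cite{DX}, is
\begin{equation}\label{eq:conj}
p_{O,O'}=(-1)^{\dim O'-\dim O}\,m_{O,O'} .
\end{equation}
It says that the semicanonical basis is the \emph{microlocal basis}, the one given by the fundamental classes of the components of Lusztig's nilpotent variety (see \cite{He}). It is modelled on a conjecture of Lusztig for Weyl groups \cite{Lu3}. Deng and Xu proved it in type $A_2$, and reduced type $A$ to a statement on nearby cycles.

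The number $m_{O,O'}$ is the dimension of a Morse group $\cN_{O,O'}$, which carries a monodromy operator $\theta$. We prove that the correct formula has a trace in place of this dimension.

\begin{theorem}[Theorem \ref{th:trace}]
For every Dynkin quiver,
$$p_{O,O'}=(-1)^{\dim O'-\dim O}\tr(\theta,\cN_{O,O'}).$$
\end{theorem}

The operator $\theta$ is trivial when the conormal variety of $O$ has a dense orbit (Theorem \ref{th:gradable}). It is not trivial in general.

\begin{theorem}[Theorem \ref{th:main}]
The conjecture \eqref{eq:conj} is false for every quiver of type $D_n$ ($n\ge6$), $E_7$ or $E_8$. In these types the semicanonical and microlocal bases differ, even up to rescaling and reordering.
\end{theorem}

The trace formula implies a parity constraint. If \eqref{eq:conj} holds, then the types of all finite nonempty flag varieties of a generic module have the same parity. We violate this by finding a M\"obius band with eleven faces in the cluster quiver of a reduced word of type $D_6$. The version of \eqref{eq:conj} without the sign also fails, for a simpler reason (Section \ref{sec:example}).

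The main tool for the trace formula is A'Campo's theorem \cite{AC}. Vanishing cycles were used to describe quantum cluster variables by Efimov \cite{Ef} and Davison \cite{Da}. The difference between trace and dimension parallels the difference between ordinary and weighted Euler characteristics in Donaldson--Thomas theory \cite{Be}. Our parity constraint is analogous to the parity conjecture for $\mathrm{Hilb}^n(\CC^3)$, disproved in \cite{GGGL}. The passage from flags to quiver Grassmannians, and the use of generic presentations, come from \cite{GLS3}.

Our counterexample uses the branch node of the Dynkin diagram. We do not decide \eqref{eq:conj} in types $A_n$ ($n\ge5$), $D_4$, $D_5$ and $E_6$, nor Lusztig's conjecture for Weyl groups.

\section{Definitions and main results}\label{sec:main}

Let $Q$ be a quiver without loops, with vertex set $I$. Fix an $I$-graded complex vector space $V$ of dimension vector $\nu$. Let $E$ be the space of representations of $Q$ on $V$, and let $G=\prod_i GL(V_i)$. The trace pairing identifies $E^*$ with the space of representations of the opposite quiver. A pair $M=(x,\xi)\in E\times E^*$ is a $\Pi$-module exactly when $\xi$ annihilates the tangent space $T_x(Gx)$. The nilpotent modules form a variety $\Lambda_\nu$ of pure dimension $\dim E$ \cite{Lu2}.

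For $\ii=(i_1,\dots,i_m)\in I^m$ and $\bfa\in\ZZ_{\ge0}^m$, a \emph{flag of type} $(\ii,\bfa)$ is a chain of graded subspaces $0=U_0\subset\dots\subset U_m=V$ such that $U_k/U_{k-1}$ has dimension $a_k$ and is concentrated at $i_k$. (We number the steps from the bottom, so our words are those of \cite{BR} read backwards.) Let $\cF_{\ii,\bfa}(M)$ be the projective variety of such flags consisting of submodules of $M$.

Let $Y_{\ii,\bfa}$ be the variety of pairs $(x,U)$, where $x\in E$ and $U$ is an $x$-stable flag of type $(\ii,\bfa)$. It is a vector bundle over a flag manifold, of total dimension
\begin{equation}\label{eq:D}
D_{\ii,\bfa}=\sum_{k<l}a_ka_l\big(\delta_{i_k,i_l}+\#\{\text{arrows } i_l\to i_k\}\big).
\end{equation}
The projection $\pi:Y_{\ii,\bfa}\to E$ is projective. Put $L_{\ii,\bfa}=R\pi_*\QQ$.

Given a holomorphic function $h$ on a complex manifold and a constructible complex $K$, let $\Phi_hK$ be the complex of vanishing cycles on $h^{-1}(0)$. We normalize it so that its stalk cohomology at $y$ is $H^*(B,B\cap h^{-1}(\epsilon);K)$, where $B$ is a small ball around $y$. Let $\theta$ be its monodromy, and write $\str(\theta,H^*)=\sum_j(-1)^j\tr(\theta,H^j)$.

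For $M=(x,\xi)\in\Lambda_\nu$ choose a \emph{slice} $N=x+N_0$, where $N_0$ is a linear complement of $T_x(Gx)$ in $E$. Regard $\xi$ as the function $x'\mapsto\langle\xi,x'-x\rangle$ on $N$. For an equivariant constructible complex $K$ on $E$, set
$$H^j_M(K)=H^j\big(\Phi_\xi(K|_N)_x\big).$$

\begin{theorem}\label{th:euler}
For every $M\in\Lambda_\nu$, every slice and every $(\ii,\bfa)$,
$$\chi(\cF_{\ii,\bfa}(M))=\str\big(\theta,H^*_M(L_{\ii,\bfa})\big).$$
\end{theorem}

From now on $Q$ is a Dynkin quiver. Then $E$ has finitely many orbits $O$, and the irreducible components of $\Lambda_\nu$ are the conormal varieties $Z_O=\overline{T^*_OE}$.

Let $U_+$ be the positive part of the quantized enveloping algebra over $\ZZ[v^{\pm1}]$. It is spanned by the products of divided powers $e_\ii^\bfa=e_{i_m}^{[a_m]}\cdots e_{i_1}^{[a_1]}$. Let $IC_O$ be the intersection complex of $\overline O$, normalized to be $\QQ$ in degree $0$ on $O$. By Lusztig's construction of the canonical basis $\{b_O\}$ \cite{Lu1,Lu2}, there are integers $n_{O,r}\ge0$, depending on $(\ii,\bfa)$, such that
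\begin{equation}\label{eq:decomp}
L_{\ii,\bfa}\cong\bigoplus_{O,r}IC_O[-2r]^{\oplus n_{O,r}},\qquad
e_\ii^\bfa=\sum_{O,r}n_{O,r}\,v^{2r+\dim O-D_{\ii,\bfa}}\,b_O .
\end{equation}
Let $U_+^*$ be the graded dual of $U_+$, with dual basis $\{b_O^*\}$. In terms of the bar-invariant monomials $t^\bfa$ of a quantum polynomial algebra, the Feigin homomorphism is $\Psi_\ii(\varphi)=\sum_\bfa\varphi(e_\ii^\bfa)\,t^\bfa$ (see \cite[Section 3]{BR}).

Define the \emph{quantum flag character} of $M=(x,\xi)$, with $x\in O$, by
\begin{equation}\label{eq:char}
X_{M,\ii}=\sum_\bfa\sum_j(-1)^j\,v^{\,j+\dim O-D_{\ii,\bfa}}\,
\tr\big(\theta,H^j_M(L_{\ii,\bfa})\big)\,t^\bfa .
\end{equation}

\begin{theorem}\label{th:character}
For every $M\in\Lambda_\nu$, with a fixed slice, there is a unique $X_M\in U_+^*$ such that $\Psi_\ii(X_M)=X_{M,\ii}$ for all words $\ii$. Its specialization at $v=1$ is the linear form $e_\ii^\bfa\mapsto\chi(\cF_{\ii,\bfa}(M))$.
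\end{theorem}

\begin{remark}
If $\xi=0$, then $\theta=1$ and $H^*_M(L_{\ii,\bfa})=H^*(\cF_{\ii,\bfa}(M))$. By \cite{Lu1}, the Poincar\'e polynomial of this variety at $v=\sqrt q$ counts its $\mathbb F_q$-points. So \eqref{eq:char} becomes the character of \cite{BR} for the representation $x$, multiplied by $v^{-\operatorname{codim}O}$.
\end{remark}

For generic $M\in Z_O$, let $\rho_O$ be the linear form $e_\ii^\bfa\mapsto\chi(\cF_{\ii,\bfa}(M))$ on $U_+|_{v=1}$. The $\rho_O$ form the dual semicanonical basis \cite{Lu4,GLS1}, so that $p_{O,O'}=\rho_O(b_{O'})$.

For generic $M\in Z_O$, stratified Morse theory \cite{GM,KS} shows that $H^*_M(IC_{O'})$ is concentrated in degree $\dim O'-\dim O$. This space is the Morse group $\cN_{O,O'}$, and $m_{O,O'}=\dim\cN_{O,O'}$. The dual microlocal basis consists of the forms $\mu_O$ with $\mu_O(b_{O'})=(-1)^{\dim O'-\dim O}m_{O,O'}$. Thus \eqref{eq:conj} reads $\rho_O=\mu_O$.

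\begin{theorem}\label{th:trace}
For all orbits $O,O'$ one has
$$p_{O,O'}=(-1)^{\dim O'-\dim O}\tr(\theta,\cN_{O,O'}).$$
For generic $M\in Z_O$ one has $X_M=\sum_{O'}p_{O,O'}\,b^*_{O'}$. These elements do not depend on the slices, and they form a bar-invariant basis of $U_+^*$ which specializes to the dual semicanonical basis.
\end{theorem}

The eigenvalues of $\theta$ are roots of unity, so we obtain the following.

\begin{corollary}
One always has $|p_{O,O'}|\le m_{O,O'}$, and \eqref{eq:conj} holds if and only if $\theta$ is unipotent on $\cN_{O,O'}$. If the characteristic cycle of $IC_{O'}$ is irreducible, then $b_{O'}$ specializes to an element of the semicanonical basis.
\end{corollary}

Call $M=(x,\xi)$ \emph{gradable} if there is a cocharacter $\lambda:\CC^\times\to G$ with $\lambda(z)x=x$ and $\lambda(z)\xi=z\xi$ for all $z$.

\begin{theorem}\label{th:gradable}
If the generic module in $Z_O$ is gradable, then $\rho_O=\mu_O$. This is the case whenever $Z_O$ contains a dense $G$-orbit.
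\end{theorem}

In particular, \eqref{eq:conj} is true in types $A_n$ with $n\le4$, where $\Pi$ has finite representation type. Theorems \ref{th:euler}, \ref{th:character}, \ref{th:trace} and \ref{th:gradable} are proved in Section \ref{sec:vanishing}.

Now let $Q$ be any orientation of the diagram $D_6$ with edges $12,23,34,45,46$, and put
\begin{equation}\label{eq:data}
\begin{aligned}
\nu&=(2,4,6,6,3,3),\\
\ii&=(3,4,2,3,5,1,4,2,3,6,4,3,5,4,2,3,6,1,4,2,3),\\
\bfa^0&=(2,2,2,1,2,2,1,1,0,3,2,2,1,1,1,1,0,0,0,0,0),\\
\bfa^1&=(1,1,1,1,1,1,1,1,1,2,2,1,2,1,1,1,1,1,1,1,1).
\end{aligned}
\end{equation}

\begin{maintheorem}\label{th:main}
There is a component $Z_O$ of $\Lambda_\nu$ with the following properties.

(a) For generic $M\in Z_O$, each of $\cF_{\ii,\bfa^0}(M)$ and $\cF_{\ii,\bfa^1}(M)$ is a single point, while $D_{\ii,\bfa^0}=85$ and $D_{\ii,\bfa^1}=92$.

(b) There is an orbit $O'$ such that
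$$p_{O,O'}>0>(-1)^{\dim O'-\dim O}m_{O,O'} .$$

(c) The form $\rho_O$ is not proportional to any element of the dual microlocal basis.
\end{maintheorem}

The proof is in Section \ref{sec:mobius}, after preparations in Section \ref{sec:flags}. Extending $\nu$ by zero changes none of the varieties involved, so the theorem applies to every Dynkin diagram containing $D_6$.

\section{Vanishing cycles and proofs of Theorems \ref{th:euler}, \ref{th:character}, \ref{th:trace} and \ref{th:gradable}}\label{sec:vanishing}

Fix $M=(x,\xi)\in\Lambda_\nu$ and $(\ii,\bfa)$, and let $O=Gx$. Shrink $N$ to a small ball around $x$, so that it is transverse to all orbits it meets. Since $\pi$ is equivariant, $Y_N=\pi^{-1}(N)$ is then a complex manifold of dimension
$$d=D_{\ii,\bfa}-\dim O .$$
Let $h=\xi\circ\pi:Y_N\to\CC$. Vanishing cycles commute with proper direct image, so
\begin{equation}\label{eq:base}
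H^*_M(L_{\ii,\bfa})=H^*\big(\pi^{-1}(x),\Phi_h\QQ\big),
\end{equation}
compatibly with $\theta$.

\begin{lemma}\label{le:crit}
The critical points of $h$ in $\pi^{-1}(x)$ are exactly the flags in $\cF_{\ii,\bfa}(M)$.
\end{lemma}

\begin{proof}
Let $E^U\subset E$ be the subspace of representations preserving a flag $U$. The image of $d\pi$ at $(x,U)$ is $T_xO+E^U$, which is the direct sum of $T_xO$ and its intersection with $N_0$. Since $\xi$ kills $T_xO$, the point is critical if and only if $\xi$ kills $E^U$.

Split the flag. As $Q$ has no loops, $E^U$ consists of the strictly block triangular representations. Its annihilator under the trace pairing consists of the block triangular elements of $E^*$. These are the $\xi$ that preserve $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:euler}]
Triangulate $\pi^{-1}(x)$ so that the cohomology sheaves of $\Phi_h\QQ$ are constant on open simplices. Additivity of traces on compactly supported cohomology, together with \eqref{eq:base}, gives
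$$\str\big(\theta,H_M^*(L_{\ii,\bfa})\big)=\int_{\pi^{-1}(x)}\str\big(\theta,(\Phi_h\QQ)_y\big)\,d\chi(y).$$
The integrand vanishes at regular points of $h$. At a critical point $y$ it equals $1-\ell_y$, where $\ell_y$ is the Lefschetz number of the monodromy of the Milnor fibre. A'Campo's theorem \cite{AC} states that $\ell_y=0$ whenever the germ of $h$ lies in the square of the maximal ideal. The critical point need not be isolated, and for the zero germ the Milnor fibre is empty. By Lemma \ref{le:crit}, the integrand is therefore the characteristic function of $\cF_{\ii,\bfa}(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:character}]
Define a linear form of weight $\nu$ by
\begin{equation}\label{eq:XM}
X_M(b_{O'})=\sum_j(-1)^jv^{\,j+\dim O-\dim O'}\tr\big(\theta,H_M^j(IC_{O'})\big).
\end{equation}
The traces are rational, and by the monodromy theorem they are sums of roots of unity. Hence they are integers. The functor $H^*_M$ and its automorphism $\theta$ commute with direct sums and shifts. So \eqref{eq:decomp} shows that $X_M(e^\bfa_\ii)$ is the coefficient of $t^\bfa$ in \eqref{eq:char}. Uniqueness holds because the $e^\bfa_\ii$ span $U_+$. The last assertion is Theorem \ref{th:euler}.
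\end{proof}

\begin{proof}[Proof of Theorem \ref{th:trace}]
For generic $M\in Z_O$, only $j=\dim O'-\dim O$ contributes to \eqref{eq:XM}. Thus $X_M(b_{O'})$ is the constant $(-1)^{\dim O'-\dim O}\tr(\theta,\cN_{O,O'})$. By Theorem \ref{th:character} its value at $v=1$ is $p_{O,O'}$. This proves both formulas.

The group $\cN_{O,O'}$ vanishes unless $O\subset\overline{O'}$, and $\cN_{O,O}=\QQ$ with $\theta=1$. So the integer matrix $(p_{O,O'})$ is unitriangular, and the remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gradable}]
Let $M$ be generic and gradable, with cocharacter $\lambda$. Choose a $\lambda$-stable slice, and a ball in it that is stable under $\lambda(S^1)$. The circle acts on the function $\xi$ with weight one. Its action therefore lifts the rotation of the circle $|\xi|=\epsilon$ and trivializes the Milnor fibration. Since $IC_{O'}$ is equivariant, the action trivializes this complex along the fibration as well. Hence $\theta=1$, and Theorem \ref{th:trace} gives $\rho_O=\mu_O$.

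Suppose that the orbit of $M=(x,\xi)$ is dense in $Z_O$. Then this orbit is stable under rescaling of $\xi$. So the group
$$H=\{(g,z)\in G\times\CC^\times: gx=x,\ g\xi=z\xi\}$$
maps onto $\CC^\times$, with connected kernel $\Aut(M)$. A maximal torus of $H$ also maps onto $\CC^\times$. Its intersection with $\Aut(M)$ is a maximal torus of $\Aut(M)$, hence connected. A surjection of tori with connected kernel splits, and a splitting gives the required $\lambda$.
\end{proof}

The following lemma is the source of the parity constraint.

\begin{lemma}\label{le:parity}
Let $M\in Z_O$ be generic. Suppose that $\cF_{\ii,\bfa}(M)$ is finite and nonempty, and that $d=D_{\ii,\bfa}-\dim O$ is odd. Then there is an orbit $O'$ with $p_{O,O'}>0>(-1)^{\dim O'-\dim O}m_{O,O'}$.
\end{lemma}

\begin{proof}
We first check that, for small $N$, all critical points of $h$ lie over $x$. Suppose that there is one over $x'\in N\cap O'$. Then $\xi$ vanishes on $T_{x'}O'\cap N_0$. By transversality there is a unique covector $\xi'$ conormal to $O'$ at $x'$ that agrees with $\xi$ on $N_0$, and $\xi'\to\xi$ as $x'\to x$. A generic $M$ lies on no component other than $Z_O$. So for $x'$ near $x$ we must have $O'=O$, and hence $x'=x$.

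By Lemma \ref{le:crit}, the critical points of $h$ are therefore isolated. By Milnor's bouquet theorem, $\Phi_h\QQ$ is supported on these points and concentrated in degree $d$. So $H_M^*(L_{\ii,\bfa})$ is concentrated in degree $d$, and Theorem \ref{th:euler} gives
$$\tr\big(\theta,H^d_M(L_{\ii,\bfa})\big)=-|\cF_{\ii,\bfa}(M)|<0 .$$
By \eqref{eq:decomp}, this space is a direct sum of groups $\cN_{O,O'}$ with $\dim O'-\dim O$ odd. On one of them $\theta$ has negative trace. Now apply Theorem \ref{th:trace}.
\end{proof}

\section{Flags, Grassmannians and generic cokernels}\label{sec:flags}

The results of this section are versions of results in \cite{GLS2,GLS3}. We include proofs of the forms we need.

Let $\ii=(i_1,\dots,i_m)$ be a reduced word. Let $k^-$ and $k^+$ be the previous and the next occurrence of the letter $i_k$. Call $k$ \emph{frozen} if there is no next occurrence, and \emph{exchangeable} otherwise. Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights, and write $|X|$ for the dimension vector of $X$ in the root lattice. We use Crawley-Boevey's formula \cite{CB}:
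\begin{equation}\label{eq:CB}
(|X|,|Y|)=\dim\Hom(X,Y)+\dim\Hom(Y,X)-\dim\Ext^1(X,Y).
\end{equation}

Let $1_i\in\Pi$ be the idempotent at $i$, let $S_i$ be the simple module, and let $I_i=\Pi(1-1_i)\Pi$. For a $\Pi$-module $M$, let $\soc_kM$ be the submodule annihilated by $I_{i_1}\cdots I_{i_k}$. Then $\soc_kM/\soc_{k-1}M$ is the $S_{i_k}$-isotypic part of the socle of $M/\soc_{k-1}M$. Denote its dimension by $a_k(M)$. Put
$$T_k=\Pi 1_{i_k}/I_{i_1}\cdots I_{i_k}1_{i_k},\qquad T=\bigoplus_kT_k,\qquad\cE=\End_\Pi(T)^{op}.$$
The $\cE$-module $F(M)=\Hom(T,M)$ has components $F(M)_k=1_{i_k}\soc_kM$. We use the following known facts.

\smallskip
(T1) \cite{BIRS,GLS2} One has $\Ext^1(T,T)=0$ and $|T_k|=\omega_{i_k}-s_{i_1}\cdots s_{i_k}\omega_{i_k}$. Each $T_k$ embeds in a direct sum of modules $T_l$ with $l$ frozen.

(T2) \cite[Section III.4]{BIRS} The algebra $\cE$ is generated by its idempotents and by elements acting on $F(M)$ in one of two ways. The first kind are the inclusions $F(M)_k\to F(M)_{k^+}$. The second kind are the maps $F(M)_k\to F(M)_l$ induced by an arrow $i_k\to i_l$ of the double quiver, where $l$ is the last occurrence of $i_l$ before $k$.

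(T3) \cite[Section 6]{BIRSm} The quotient of $\cE$ by the frozen idempotents is the Jacobian algebra of the following quiver with potential. The vertices are the exchangeable indices. There are \emph{horizontal} arrows $k\to k^+$, and \emph{slanted} arrows $k\to l$ whenever $l<k<l^+<k^+$ and $i_k,i_l$ are adjacent. The potential is a signed sum of the \emph{faces}. A face is a cycle made of two slanted arrows $k\to l\to k'$ with $i_k=i_{k'}$, followed by the horizontal path from $k'$ to $k$.
\smallskip

For a set $J$ of exchangeable indices, let $\cE_J$ be the quotient of $\cE$ by the idempotents outside $J$. It is the Jacobian algebra of the full subquiver on $J$, with the faces contained in $J$.

\begin{lemma}\label{le:socle}
(a) If $S_j\subset T_l$, then $(s_{i_1}\cdots s_{i_l}\omega_{i_l},\alpha_j)<0$.

(b) One has $a_k(T_l)=(s_{i_{k+1}}\cdots s_{i_l}\omega_{i_l},\alpha_{i_k})$ for $k\le l$, and $a_k(T_l)=0$ for $k>l$.
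\end{lemma}

\begin{proof}
Put $\omega=\omega_{i_l}$ and $\gamma=s_{i_1}\cdots s_{i_l}\omega$. The module $X=T_l/S_j$ is generated by one element at $i_l$. By \eqref{eq:CB},
$$(|X|,|X|)\le2\dim\End X\le2(\omega,|X|).$$
Since $\omega-|X|=\gamma+\alpha_j$, this says $(\gamma+\alpha_j,\gamma+\alpha_j)\le(\omega,\omega)=(\gamma,\gamma)$, which gives (a).

For (b), let $T^{(k)}=\Pi1_{i_l}/I_{i_{k+1}}\cdots I_{i_l}1_{i_l}$. The kernel of $T^{(k-1)}\to T^{(k)}$ is a sum of copies of $S_{i_k}$. Since $\ii$ is reduced, $(s_{i_{k+1}}\cdots s_{i_l}\omega,\alpha_{i_k})\ge0$. So (a), applied to the word $(i_{k+1},\dots,i_l)$, shows that $T^{(k)}$ has no submodule $S_{i_k}$. By induction, $T_l/\soc_kT_l=T^{(k)}$. Now (b) follows from (T1).
\end{proof}

\begin{lemma}\label{le:flags}
Suppose that $\soc_mM=M$. Let $\bfn\in\ZZ_{\ge0}^m$ vanish at the frozen indices, and put $a_k=a_k(M)-n_k+n_{k^-}$, where $n_{k^-}=0$ if $k$ is a first occurrence. Then $\cF_{\ii,\bfa}(M)$ is isomorphic to the variety of quotients of $F(M)$ with dimension vector $\bfn$.
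\end{lemma}

\begin{proof}
A flag $U\in\cF_{\ii,\bfa}(M)$ satisfies $U_k\subset\soc_kM$. The subspaces $F'_k=1_{i_k}U_k$ have codimension $n_k$ in $F(M)_k$, and they form an $\cE$-submodule by (T2).

Conversely, given such a submodule $F'$, let $1_iU_k=F'_l$, where $l\le k$ is maximal with $i_l=i$. If there is no such $l$, let $1_iU_k=0$. The inclusions between the $\soc_kM$, and the actions of arrows on them, are natural in $M$. So they are given by elements of $\cE$. Hence $U$ is a flag of submodules. One has $U_m=M$ because $\bfn$ vanishes at frozen indices. The two constructions are mutually inverse.
\end{proof}

Let $T',T''$ be direct sums of modules $T_k$, and let $f:T''\to T'$ be injective, with cokernel $M_f$. Then $\soc_mM_f=M_f$, and by (T1) the sequence
$$0\to F(T'')\to F(T')\to F(M_f)\to0$$
is exact. It follows that
\begin{equation}\label{eq:additive}
a_k(M_f)=a_k(T')-a_k(T'').
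\end{equation}
The $\cE$-modules $F(T'')$ and $F(T')$ are projective. Let $f_J$ be the induced map between the corresponding projective $\cE_J$-modules. The assignment $f\mapsto f_J$ is a surjective linear map of Hom-spaces. The quotients of $F(M_f)$ supported on $J$ are precisely the quotients of $\coker f_J$.

\begin{lemma}\label{le:generic}
Let $\mathcal W\subset\Hom(T'',T')$ be a nonempty open set of injective maps, and let $\nu=|T'|-|T''|$. The modules isomorphic to some $M_f$ with $f\in\mathcal W$ contain a dense open subset of a component of $\Lambda_\nu$.
\end{lemma}

\begin{proof}
Write $[X,Y]=\dim\Hom(X,Y)$. Consider the pairs $(f,p)$, where $f\in\mathcal W$ and $p:T'\to V$ is a graded linear surjection whose kernel is the image of $f$. They form an irreducible variety of dimension $[T'',T']+\dim G$, which maps to $\Lambda_\nu$.

The fibre over $M$ has dimension at most $[T',M]+[T'',T'']$. By (T1), $[T',M]=[T',T']-[T',T'']$. So the image has dimension at least
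$$\dim G+[T'',T']+[T',T'']-[T',T']-[T'',T''].$$
By \eqref{eq:CB} and (T1), this equals $\dim G-\frac12(\nu,\nu)=\dim E=\dim\Lambda_\nu$. The image is irreducible and constructible, so the lemma follows.
\end{proof}

\section{A M\"obius band and proof of Theorem \ref{th:main}}\label{sec:mobius}

\subsection{The word and the modules}
Realize $D_6$ by $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$ for $i\le5$ and $\alpha_6=\varepsilon_5+\varepsilon_6$. Let $\ii$ be as in \eqref{eq:data}. Applying $s_{i_1},\dots,s_{i_{21}}$ in turn to $(6,5,4,3,2,1)$ gives $(-4,-5,-6,3,2,-1)$. This vector pairs negatively with exactly $21$ positive roots, so $\ii$ is reduced.

The indices $1,4,12,16$ carry the letter $3$. Starting from $\omega_3=(1,1,1,0,0,0)$, Lemma \ref{le:socle}(b) gives the following table, in which trailing zeros of $\bfa(T_l)$ are omitted.
$$\begin{array}{c|l|l}
l&\bfa(T_l)&s_{i_1}\cdots s_{i_l}\omega_3\\ \hline
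1&(1)&(1,1,0,1,0,0)\\
4&(1,1,1,1)&(1,0,0,1,1,0)\\
12&(2,2,1,1,1,1,0,1,0,1,1,1)&(0,0,-1,1,1,0)\\
16&(2,1,2,1,1,1,1,0,0,2,1,1,1,1,1,1)&(0,-1,-1,1,0,0)
\end{array}$$
Put $T''=T_1\oplus T_4$ and $T'=T_{12}\oplus T_{16}$.

\begin{lemma}\label{le:inj}
A generic $f\in\Hom(T'',T')$ is injective, and $\bfa(M_f)=\bfa^0$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:socle}(a), the socles of the four modules are sums of copies of $S_3$. Their dimensions are the entries $a_1(T_l)$. In particular, $T_1=S_3$ embeds in $T_{16}$.

A non-injective map $T_4\to T_{12}$ factors through $T_4/\soc T_4$, which has top $S_3$ and dimension vector $\alpha_2+\alpha_3+\alpha_4$. The image has $S_3$-isotypic socle, so it is $0$ or $S_3$. Thus the non-injective maps form a space of dimension $a_1(T_{12})=2$. On the other hand,
$$\dim\Hom(T_4,T_{12})=a_1(T_{12})+a_4(T_{12})=3.$$
So $T_4$ embeds in $T_{12}$, and an injective $f$ exists. The last assertion follows from \eqref{eq:additive}.
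\end{proof}

\subsection{The quiver}
The frozen indices are $13$ and $17,\dots,21$. Let $J$ consist of the fourteen exchangeable indices other than $9$. By (T3), the quiver of $\cE_J$ has $25$ arrows. We write a path as the list of its vertices, and compose paths as maps.

Fourteen of the arrows, which we call \emph{rails}, make up the four paths
\begin{align*}
\pi_1&=[12,11,5,2,1], & \pi_2&=[16,14,10,7,4],\\
\pi_3&=[12,8,4], & \pi_4&=[16,15,6,3,1].
\end{align*}
The rails form a non-oriented cycle through all of $J$, with sources $12,16$ and sinks $1,4$.

We call the other eleven arrows \emph{rungs}. The next table lists them in cyclic order, together with the face containing each rung and the following one. The last column is the cyclic derivative of the potential with respect to the rung.
$$\begin{array}{c|l|r@{\;=\;\pm\,}l}
\text{rung}&\text{face}&\multicolumn{2}{c}{\text{relation}}\\ \hline
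{[12,16]}&[12,16,14,12]&[16,14,12]&[16,15,12]\\
{[14,12]}&[14,12,11,14]&[12,11,14]&[12,16,14]\\
{[11,14]}&[11,14,10,7,11]&[14,10,7,11]&[14,12,11]\\
{[7,11]}&[7,11,5,2,7]&[11,5,2,7]&[11,14,10,7]\\
{[2,7]}&[2,7,4,2]&[7,4,2]&[7,11,5,2]\\
{[4,2]}&[4,2,1,4]&[2,1,4]&[2,7,4]\\
{[1,4]}&[1,4,3,1]&[4,2,1]&[4,3,1]\\
{[4,3]}&[4,3,8,4]&[3,1,4]&[3,8,4]\\
{[3,8]}&[3,8,15,6,3]&[8,4,3]&[8,15,6,3]\\
{[8,15]}&[8,15,12,8]&[15,6,3,8]&[15,12,8]\\
{[15,12]}&[15,12,16,15]&[12,8,15]&[12,16,15]
\end{array}$$
These are all the faces in $J$. They form a M\"obius band whose boundary is the cycle of rails.

Each rail lies on exactly one face, so its relation says that the rest of that face vanishes. In particular,
\begin{equation}\label{eq:zero}
[14,12,16]=0,\qquad[11,14,12]=0 .
\end{equation}
Every face has exactly two rungs, so every term of every relation contains a rung. Hence the quotient $R$ of $\cE_J$ by the rungs is the path algebra of the cycle of rails.

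Let $\bfn$ be the characteristic vector of $J$.

\begin{lemma}\label{le:rungs}
If all rails are nonzero in an $\cE_J$-module of dimension vector $\bfn$, then all rungs are zero.
\end{lemma}

\begin{proof}
Let $r_j$, $j\in\ZZ/11$, be the scalars by which the rungs act. The relation of the $j$-th rung shows that $r_{j-1}=0$ if and only if $r_{j+1}=0$. Since $11$ is odd, either all rungs vanish or none does. The second case contradicts \eqref{eq:zero}.
\end{proof}

\begin{lemma}\label{le:rails}
For generic $f\in\Hom(T'',T')$, every rail acts surjectively on $\coker f_J$.
\end{lemma}

\begin{proof}
The condition is open in $f_J$, so one example suffices. Let $X$ be the $\cE_J$-module with generators $e\in X_{12}$, $e'\in X_{16}$ and relations
\begin{equation}\label{eq:special}
\pi_1e=\pi_4e',\qquad\pi_3e=\pi_2e' .
\end{equation}
Put $\alpha=[12,16]$, $\beta=[16,14,12]$, $\gamma=[1,4]$ and $\delta=[4,2,1]$. By \eqref{eq:zero} and the second row of the table, $\alpha\beta=0$ and $\beta\alpha=0$. Moving a rung backwards along the rails by means of the table, we obtain
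$$\gamma\pi_1=\pm\pi_2\alpha,\quad\gamma\pi_4=\pm\pi_3\beta,\quad
\delta\pi_2=\pm\pi_1\beta,\quad\delta\pi_3=\pm\pi_4\alpha .$$
Applying $\gamma$ and $\delta$ to \eqref{eq:special} therefore gives
$$\pi_2\alpha e=\pm\pi_3\beta e',\qquad\pi_4\alpha e=\pm\pi_1\beta e' .$$

Let $X'_{12}=\langle e,\beta e'\rangle$ and $X'_{16}=\langle e',\alpha e\rangle$. We have shown that
$$\alpha X'_{12}\subset X'_{16},\quad\beta X'_{16}\subset X'_{12},\quad
\pi_1X'_{12}=\pi_4X'_{16},\quad\pi_3X'_{12}=\pi_2X'_{16}.$$
By the last two equalities, taking images along the rails defines subspaces $X'_k$ for all $k\in J$, and each rail $k\to l$ maps $X'_k$ onto $X'_l$.

The rungs preserve these subspaces too. For $[12,16]$, $[14,12]$ and $[15,12]$ this follows from the two inclusions and the first row of the table. Rows $2,\dots,6$ then give it successively for $[11,14]$, $[7,11]$, $[2,7]$, $[4,2]$ and $[1,4]$. Rows $11,10,9$ give it for $[8,15]$, $[3,8]$ and $[4,3]$. So $X'$ is a submodule containing the generators, and $X'=X$.
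\end{proof}

\begin{proposition}\label{pr:point}
For generic $f$, the module $\coker f_J$ has exactly one quotient of dimension vector $\bfn$.
\end{proposition}

\begin{proof}
By Lemmas \ref{le:rails} and \ref{le:rungs}, any such quotient is an $R$-module in which all rails are nonzero. Modulo the rungs, $\coker f_J$ has generators $e,e'$ and relations
$$c_1\pi_1e+c_4\pi_4e'=0,\qquad c_3\pi_3e+c_2\pi_2e'=0,$$
with generic scalars $c_i$. This $R$-module already has dimension vector $\bfn$. So it is the unique quotient.
\end{proof}

\subsection{Conclusion of the proof}
Let $\mathcal W$ be a nonempty open set of maps $f$ satisfying Lemma \ref{le:inj} and Proposition \ref{pr:point}. One has $|M_f|=\sum_ka^0_k\alpha_{i_k}=\nu$. By Lemma \ref{le:generic}, there is a component $Z_O$ of $\Lambda_\nu$ whose generic module $M$ is isomorphic to $M_f$ with $f\in\mathcal W$.

Lemma \ref{le:flags}, applied with the zero vector, shows that $\cF_{\ii,\bfa^0}(M)$ is a point. From \eqref{eq:data} one reads off $a^1_k=a^0_k-n_k+n_{k^-}$. So Lemma \ref{le:flags} and Proposition \ref{pr:point} show that $\cF_{\ii,\bfa^1}(M)$ is a point.

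The part of \eqref{eq:D} coming from equal letters is $\frac12\big(\sum\nu_i^2-\sum a_k^2\big)$. This is $\frac12(110-44)=33$ for $\bfa^0$, and $\frac12(110-30)=40$ for $\bfa^1$. For both vectors, and for either orientation, the edges $12,23,34,45,46$ contribute $4,12,18,9,9$ respectively. Hence $D_{\ii,\bfa^0}=85$ and $D_{\ii,\bfa^1}=92$. This proves (a).

One of $85-\dim O$ and $92-\dim O$ is odd, so Lemma \ref{le:parity} gives (b).

Finally, the matrices $(p_{O,O'})$ and $(m_{O,O'})$ are both unitriangular for the closure order. So if $\rho_O$ is proportional to $\mu_{O''}$, then $O''=O$ and $\rho_O=\mu_O$. This contradicts (b), and (c) follows. Theorem \ref{th:main} is proved. \qed

\section{Example}\label{sec:example}

We show that \eqref{eq:conj} cannot be repaired by dropping the sign. The use of a plane quartic to obtain a negative Euler characteristic goes back to Derksen, Weyman and Zelevinsky \cite{DWZ}.

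\begin{proposition}
In type $A_9$ some coefficient $p_{O,O'}$ is negative.
\end{proposition}

\begin{proof}
Order the pairs $(r,c)\in[1,5]^2$ lexicographically, and give $(r,c)$ the letter $5+r-c$. This is a reduced word $\ii$ for a Grassmannian permutation. The exchangeable indices form the square $[1,4]^2$. The arrows of (T3) go from $(r,c)$ to $(r+1,c+1)$, $(r-1,c)$ and $(r,c-1)$.

Let $J$ consist of $(3,3)$ and the nine vertices
$$(3,4),(2,4),(1,3),(1,2),(2,2),(2,1),(3,1),(4,2),(4,3).$$
These nine form a chain in this order. The only other arrows in $J$ go from $(3,4)$, $(2,2)$ and $(4,3)$ to $(3,3)$. There are no faces, so $\cE_J$ is a path algebra.

Let $X$ be a generic representation of dimension $4$ at every vertex. The arrows of the chain are invertible, so $X$ amounts to three generic $4\times4$ matrices $A_1,A_2,A_3$. A subrepresentation of dimension $1$ on the chain and $2$ at $(3,3)$ is a line $\ell$ together with a plane containing $A_1\ell$, $A_2\ell$ and $A_3\ell$. These pairs form the smooth quartic $\det(z_1A_1+z_2A_2+z_3A_3)=0$, whose Euler characteristic is $-4$.

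Lift the minimal projective resolution of $X$ to a map $T''\to T'$. By (T1), we can make this map injective by adding frozen summands to $T'$. For generic $f\in\Hom(T'',T')$, the module $\coker f_J$ is again a generic representation of the same dimension. By Lemmas \ref{le:generic} and \ref{le:flags}, there are $O$ and $\bfa$ with $\rho_O(e_\ii^\bfa)=-4$. By \eqref{eq:decomp}, this number is a nonnegative combination of the $p_{O,O'}$.
\end{proof}

\end{document}
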